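\documentclass[12pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\vb}{\mathrm{vb}}
\newcommand{\odisc}{\mathrm{odisc}}
\newcommand{\ent}{\mathrm{ent}}
\newcommand{\rms}{\mathrm{rms}}
\newcommand{\one}{\mathbf{1}}

\title{The Vector Balancing Constant for Unconditional Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For symmetric convex bodies $K,Q\subseteq\R^d$, the vector balancing constant $\vb(K,Q)$ is the least $r$ such that every finite family of vectors in $K$ has a signed sum in $rQ$. Spencer's Theorem and the recently proved Koml\'os Conjecture each evaluate it for one pair of bodies. We give an explicit formula that determines $\vb(K,Q)$ up to a universal constant for \emph{every} pair of unconditional bodies. In particular, this decides which unconditional bodies satisfy Spencer's bound $\vb(K,K)\lesssim\sqrt d$.

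The main tool is a determinant criterion for full colorings that avoids the logarithmic loss of iterated partial coloring. For arbitrary vectors in an arbitrary norm, it shows that the online version of discrepancy is equivalent, up to a universal constant, to a Gaussian entropy condition on chains of coordinate sections. The proofs are not algorithmic.
\end{abstract}

\section{Introduction}

In \emph{discrepancy theory} one is given vectors $v_1,\ldots,v_n\in\R^d$ and looks for signs $x\in\{-1,1\}^n$ that make $\sum_t x_tv_t$ short in a prescribed norm. For the incidence vectors of a set system and the $\ell_\infty$-norm, this amounts to two-coloring a ground set so that every set is split almost evenly. Spencer's Theorem~\cite{Spe85} says that vectors in $[-1,1]^d$ always have a signed sum of $\ell_\infty$-norm $O(\sqrt d)$. Its proof uses the \emph{partial coloring method} of Beck~\cite{Bec81}, which fixes a constant fraction of the signs and then repeats. The method is very general and can be made algorithmic~\cite{Ban10,LM12,Rot14}, but the errors of its $\log n$ rounds add up.

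For symmetric convex bodies $K,Q\subseteq\R^d$, the \emph{vector balancing constant} $\vb(K,Q)$ is the least $r\ge0$ such that for every $n$ and all $v_1,\ldots,v_n\in K$ some signed sum lies in $rQ$. We write $B_p^d$ for the unit ball of $\ell_p^d$, $a\lesssim b$ if $a\le Cb$ for a universal constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Three lines of work on this quantity lead to the present paper.

\paragraph{Zonotopes.} Schechtman asked whether Spencer's bound $\vb(K,K)\lesssim\sqrt d$ extends from the cube to all zonotopes. Heck, Reis and Rothvoss~\cite{HRR22} bounded the Gaussian measure of the sections of a zonotope and obtained $\sqrt d\log\log\log d$, where the extra factor counts rounds of partial coloring. Reis~\cite{Rei26} answered the question by showing that the errors of the rounds decay geometrically. The linear-size sparsifiers of Reis and Rothvoss~\cite{RR26} give a second proof. Geometric decay also underlies the tight bounds for pairs of $\ell_p$-balls in~\cite{RR23}.

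\paragraph{The Koml\'os problem.} For the pair $(B_2^d,B_\infty^d)$ there is no such decay. Banaszczyk's Theorem~\cite{Ban98} gives $O(\sqrt{\log d})$, and the conjectured $O(1)$ was proved by Guo, Fang and Lu~\cite{GFL26}; see Karingula and Lovett~\cite{KL26} for an elementary proof. Their criterion asks for a probability density on $Q$ that changes little when shifted by any one of the vectors. It makes no use of the possibility that the vectors cancel each other.

\paragraph{General bodies.} Dadush, Nikolov, Talwar and Tomczak-Jaegermann~\cite{DNTT18} showed that volumes of coordinate sections determine hereditary discrepancy in any norm up to a factor $O(\log n)$. This factor cannot be removed, as the three permutations of Newman, Neiman and Nikolov~\cite{NNN12} show. So the loss from iterating is real for some bodies and absent for others, and one would like to know exactly how much of it is real.

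\subsection{Our contributions}

A convex body is \emph{unconditional} if it is invariant under changing the signs of coordinates. These are the unit balls of finite-dimensional Banach lattices. They include all $\ell_p$, Lorentz and Orlicz balls and their weighted and mixed versions. For such a body $K$, let
\[
 \rms(K):=\big\{(\E[v_1^2]^{1/2},\ldots,\E[v_d^2]^{1/2}) : v\text{ is a random vector in }K\big\}.
\]
We write $y^*_m$ for the $m$-th largest of $|y_1|,\ldots,|y_d|$, $w\odot s$ for the coordinatewise product, and $Q^\circ$ for the polar of $Q$. Our main result is the following formula.

\begin{theorem}\label{thm:main}
For any unconditional convex bodies $K,Q\subseteq\R^d$ one has
\[
 \vb(K,Q)\;\asymp\;\max_{w\in Q^\circ}\ \sum_{j=0}^{\lfloor\log_2d\rfloor}2^{3j/2}\max_{s\in\rms(K)}(w\odot s)^*_{2^j}.
\]
\end{theorem}

Taking $Q=K$ answers Schechtman's question for each unconditional body. For example, if $K$ is $2$-convex, meaning $\rms(K)\subseteq K$, then $\|w\odot s\|_1\le1$ and the sum is $O(\sqrt d)$. The formula is simpler when the target has more symmetry.

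\begin{corollary}\label{cor:sym}
Let $K,Q\subseteq\R^d$ be unconditional convex bodies and suppose that $Q$ is invariant under permutations of the coordinates. Set $t_m:=\max_{s\in\rms(K)}s^*_m$. Then
\[
 \vb(K,Q)\asymp\big\|(\sqrt m\,t_m)_{m=1}^d\big\|_Q.
\]
\end{corollary}

For the cube this reads $\vb(K,B^d_\infty)\asymp\max_m\sqrt m\,t_m$, which contains both Spencer's Theorem and the Koml\'os bound. It also gives $O(1)$ for $K=B_2^d+\prod_{m}[-m^{-1/2},m^{-1/2}]$, where the Koml\'os bound gives only $O(\sqrt{\log d})$.

The technique behind the upper bound applies to all vectors and all norms, and it loses only a constant for the following stronger form of balancing. Let $V\in\R^{d\times n}$ have columns $v_1,\ldots,v_n$. A player knows the vectors and the order in which they will be presented. When $v_t$ is presented, an adversary reveals a shift $f_t\in[-\frac12,\frac12]$, and the player must then fix $x_t\in\{-1,1\}$. The \emph{online discrepancy} $\odisc(V,Q)$ is the infimum of all $r>0$ such that, for every order, the player can force $V(x-f)\in rQ$. Taking $f=0$ shows that it is an upper bound on the ordinary discrepancy.

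For a random vector $X\in\R^n$, let $D_k(X)$ be the expected relative entropy of the conditional law of $(X_1,\ldots,X_k)$ given $(X_{k+1},\ldots,X_n)$, with respect to the standard Gaussian measure $\gamma_k$.

\begin{definition}
Let $\ent(V,Q)$ be the infimum of all $r>0$ with the following property. However the columns of $V$ are numbered, there is a random vector $X\in\R^n$ with $VX\in rQ$ almost surely and $D_k(X)\le3k$ for all $k\in[n]$.
\end{definition}

For a single $k$, such an $X$ exists exactly when the section of $\{x:Vx\in rQ\}$ by the first $k$ coordinates has Gaussian measure at least $e^{-3k}$. This is the usual hypothesis for one round of partial coloring. The definition asks that one random vector certify a whole chain of sections at once. Our main technical result says that this is the right condition.

\begin{theorem}\label{thm:ent}
For any $V\in\R^{d\times n}$ and any symmetric convex body $Q\subseteq\R^d$,
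\[
 \ent(V,Q)\le\odisc(V,Q)\lesssim\ent(V,Q).
\]
\end{theorem}

The proof also shows that two systems of constraints can be imposed together at constant cost. For hereditary discrepancy this is false by~\cite{NNN12}.

\begin{theorem}\label{thm:cap}
For any $V\in\R^{d\times n}$ and symmetric convex bodies $Q_1,Q_2\subseteq\R^d$ one has $\odisc(V,Q_1\cap Q_2)\lesssim\odisc(V,Q_1)+\odisc(V,Q_2)$.
\end{theorem}

The rounding step in all proofs is that of Guo, Fang and Lu. Letting later variables compensate for earlier ones is the idea of the Gram--Schmidt walk~\cite{BDGL18}. The two were combined, with adaptive shifts and slabs that bound the compensation, in the proof of the Euclidean Steinitz theorem~\cite{OAI26}. The new ingredients here are a determinant bound that finds the compensations, a sampling argument that makes them short, and an averaging of strategies that passes from most vectors to all of them.

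\section{Preliminaries}

For a positive definite matrix $A$ and an index set $S$, we write $A_S$ for the principal submatrix, with $\det A_\emptyset=1$. For weights $w\in\R^n$ we write $w(S)=\sum_{t\in S}w_t$.

\paragraph{Probability.} All densities in this paper have a finite first moment. The \emph{Fisher information matrix} of a $C^1$ density $\rho$ is $\mathcal I(\rho)=\int_{\rho>0}\nabla\rho\nabla\rho^\top/\rho$. By Cauchy--Schwarz,
\begin{equation}\label{eq:fisher}
 \|\rho(\cdot+z)-\rho\|_1\le\int|\langle\nabla\rho,z\rangle|\le\sqrt{z^\top\mathcal I(\rho)z}.
\end{equation}
Marginals of log-concave functions are log-concave~\cite{Pre73}, and a law with a log-concave density with respect to $\gamma_n$ has covariance at most $I_n$~\cite{BL76}. The next result is needed for Theorems~\ref{thm:ent} and~\ref{thm:cap}, but not for Theorem~\ref{thm:main}.

\begin{theorem}[{\cite[Theorem 5.3]{RH26}}]\label{thm:harge}
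Let $X$ be an isotropic log-concave random vector in $\R^n$ and let $P$ be a symmetric convex body. Then there is a smooth probability density $\rho$ supported in $P$ with $\mathcal I(\rho)\preceq C(\E\|X\|_P)^2I_n$, where $C$ is a universal constant.
\end{theorem}

\paragraph{Discrepancy theory.} For lower bounds we use the standard comparison of linear and hereditary discrepancy.

\begin{theorem}[\cite{LSV86}]\label{thm:lsv}
If the columns of $V\in\R^{d\times n}$ lie in $K$, then for every $f\in[-1,1]^n$ there is an $x\in\{-1,1\}^n$ with $\|V(x-f)\|_Q\le2\,\vb(K,Q)$.
\end{theorem}

For upper bounds we use a game whose strategies can be averaged. Let $G\subseteq[n]$ and $b>0$. At steps $t=1,\ldots,n$ the player announces a \emph{bias} $c_t\in[-b,b]$. The adversary then chooses a \emph{noise} $\varepsilon_t\in[-1,1]$, which must be $0$ if $t\notin G$. We call $v_1,\ldots,v_n$ \emph{$(G,b)$-steerable into $Q$} if the player can force $\sum_t(c_t+\varepsilon_t)v_t\in Q$. The argument of~\cite{GFL26,KL26} gives the following; we include the proof in Appendix~\ref{app}.

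\begin{lemma}\label{lem:steer}
Let $\rho$ be an even probability density supported in a closed convex set $Q\subseteq\R^N$. Suppose that $\|\rho(\cdot+su_t)-\rho\|_1\le|s|/8$ for all $s\in\R$ and $t\in[n]$. Then $u_1,\ldots,u_n$ are $([n],\frac54)$-steerable into $Q$.
\end{lemma}

\section{From determinants to full colorings}

In this section $V\in\R^{d\times n}$, and $Q\subseteq\R^d$ is closed, symmetric and convex, but possibly unbounded. We call a matrix $A\succeq I_n$ \emph{admissible for $(V,Q)$} if some even probability density $\rho$ supported in $Q$ satisfies
\[
 \|\rho(\cdot+Vz)-\rho\|_1\le\sqrt{z^\top Az}\qquad\text{for all }z\in\R^n.
\]
Lemma~\ref{lem:steer} applies, after scaling, if an admissible matrix has bounded diagonal. We will need much less. For weights $w\in\R^n_{>0}$ define
\[
 \Lambda_w(A):=\int_0^\infty\ln\det A_{\{t\,:\,w_t>\lambda\}}\,d\lambda.
\]
If $w_1\ge\cdots\ge w_n$ and $w_{n+1}:=0$, then
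\begin{equation}\label{eq:abel}
 \Lambda_w(A)=\sum_{k=1}^n(w_k-w_{k+1})\ln\det A_{[k]}\quad\text{and}\quad\|w\|_1=\sum_{k=1}^n(w_k-w_{k+1})k.
\end{equation}

\begin{theorem}\label{thm:det}
Let $\alpha\ge1$. Suppose that for every $w\in\R^n_{>0}$ there is an admissible $A$ with $\Lambda_w(A)\le\alpha\|w\|_1$. Then $\odisc(V,Q)\le C(\alpha)$, where $C(\alpha)$ depends only on $\alpha$.
\end{theorem}

The hypothesis does not depend on how the columns are numbered, so we assume that they are presented in the order $1,\ldots,n$. The weights need not be monotone in this order. For the rest of the section we assume the hypothesis and set $\eta:=\frac1{30}$ and $L:=e^{2\alpha/\eta}$.

\subsection{Finding compensations}

We first show that most variables become cheap to move once later variables may move along with them.

\begin{lemma}\label{lem:cheap}
Let $w\in\R^n_{>0}$ and $T\subseteq[n]$. There are an admissible $A$, a set $G_T\subseteq T$ with $w(T\setminus G_T)\le\eta\,w(T)$, and for each $t\in G_T$ a vector $m_{t,T}$ supported on $\{s\in T:s>t\}$ such that
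\[
 (e_t+m_{t,T})^\top A\,(e_t+m_{t,T})\le L.
\]
In particular $\|m_{t,T}\|_2^2\le L$.
\end{lemma}

\begin{proof}
We may assume $T\ne\emptyset$. Let $\tilde w$ equal $w$ on $T$ and $w(T)/n$ elsewhere. Take an admissible $A$ with $\Lambda_{\tilde w}(A)\le\alpha\|\tilde w\|_1\le2\alpha w(T)$. For $t\notin S$ we have the Schur complement identity
\begin{equation}\label{eq:schur}
 \frac{\det A_{S\cup\{t\}}}{\det A_S}=\min\big\{(e_t+m)^\top A(e_t+m):\mathrm{supp}(m)\subseteq S\big\}\ge1.
\end{equation}
Thus $\det A_S$ is nondecreasing in $S$, while the ratio in \eqref{eq:schur} is nonincreasing in $S$. For $t\in T$, let $a_t\ge1$ be this ratio for $\{s\in T:s>t\}$. Telescoping gives $\prod_{t\in S}a_t\le\det A_S$ for every $S\subseteq T$. Hence
\[
 \sum_{t\in T}w_t\ln a_t=\int_0^\infty\sum_{t\in T:\,w_t>\lambda}\ln a_t\,d\lambda\le\Lambda_{\tilde w}(A)\le2\alpha w(T).
\]
Let $G_T:=\{t\in T:a_t\le L\}$ and let $m_{t,T}$ be the minimizer in \eqref{eq:schur}. Markov's inequality bounds $w(T\setminus G_T)$, and the last claim follows from $A\succeq I_n$.
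\end{proof}

\subsection{Making the compensations short}

A compensation of length $\sqrt L$ is too long for variables that must end up in $\{-1,1\}$. But compensations found in independent sparse random sets $T$ are nearly orthogonal, so their average is short.

\begin{lemma}\label{lem:short}
There is an $R=R(\alpha)$ such that for every $w\in\R^n_{>0}$ the following holds. There are a set $G\subseteq[n]$ with $w(G)\ge\frac9{10}\|w\|_1$, an even density $\rho$ supported in $RQ$, and for each $t\in G$ a vector $m_t$ supported on $\{t+1,\ldots,n\}$ with
\[
 \|m_t\|_2\le\tfrac1{2000}\quad\text{and}\quad\|\rho(\cdot+sV(e_t+m_t))-\rho\|_1\le\tfrac{|s|}{16}\quad\text{for all }s\in\R.
\]
\end{lemma}

\begin{proof}
For each $T\subseteq[n]$ fix the objects from Lemma~\ref{lem:cheap}, together with a density $\rho_T$ that witnesses admissibility. Put $m_{t,T}:=0$ for $t\notin G_T$. Choose $p=p(\alpha)$ such that $1/p$ is an integer and $8p+32\cdot2000^2pL\le\eta$.

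Let $T$ contain each index independently with probability $p$, and let $q_t:=\Pr[t\in G_T]\le p$. Then
\[
 \sum_tw_t(p-q_t)=\E[w(T\setminus G_T)]\le\eta p\|w\|_1,
\]
so the indices with $q_t<p/2$ have weight at most $2\eta\|w\|_1$.

Fix $t$ with $q_t\ge p/2$. We have $\E\|m_{t,T}\|_2^2\le pL$. The $s$-th coordinate of $m_{t,T}$ vanishes unless $s\ne t$ and both $s,t\in T$, an event of probability $p^2$. Cauchy--Schwarz in each coordinate therefore gives
\[
 \big\|\E[m_{t,T}]\big\|_2^2\le p^2\,\E\|m_{t,T}\|_2^2\le p^3L.
\]
Now take $M:=p^{-2}$ independent copies $T_1,\ldots,T_M$. Then
\[
 \E\Big\|\sum_{j=1}^Mm_{t,T_j}\Big\|_2^2\le MpL+M^2p^3L=\frac{2L}p.
\]
Let $N_t$ be the number of $j$ with $t\in G_{T_j}$. It is binomial with mean at least $\frac1{2p}$, so Chebyshev's inequality gives $\Pr[N_t<\frac1{4p}]\le8p$. If $N_t\ge\frac1{4p}$, put $m_t:=\frac1{N_t}\sum_jm_{t,T_j}$. The expectation of $\|m_t\|_2^2$ on this event is at most $32pL$. By Markov's inequality and the choice of $p$, with probability at least $1-\eta$ we have both $N_t\ge\frac1{4p}$ and $\|m_t\|_2\le\frac1{2000}$. Hence we can fix $T_1,\ldots,T_M$ so that the set $G$ of such indices has weight at least $(1-3\eta)\|w\|_1$.

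The convolution $\bar\rho:=\rho_{T_1}*\cdots*\rho_{T_M}$ is even and supported in $MQ$. For $t\in G$, the vector $e_t+m_t$ is the average of the $N_t$ vectors $e_t+m_{t,T_j}$ with $t\in G_{T_j}$. We shift each of the corresponding factors by its own share. Since convolution with a probability density is a contraction in $L_1$,
\[
 \|\bar\rho(\cdot+sV(e_t+m_t))-\bar\rho\|_1\le N_t\cdot\frac{|s|}{N_t}\sqrt L=|s|\sqrt L.
\]
Let $\rho$ be $\bar\rho$ dilated by the factor $16\sqrt L$, and let $R:=16M\sqrt L$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:det}}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
We proceed in two steps.

\medskip\noindent{\bf Claim I.} \emph{For every $w\in\R^n_{>0}$ there is a set $G$ with $w(G)\ge\frac9{10}\|w\|_1$ such that $v_1,\ldots,v_n$ are $(G,\frac{13}{10})$-steerable into $RQ$.}

\smallskip\noindent Take $G,\rho,m_t$ from Lemma~\ref{lem:short}. Let $\delta:=\frac1{20}$ and, as in~\cite{SV26}, consider the density $q(y)=\prod_s\delta^{-1}\cos^2(\frac{\pi y_s}{2\delta})$ on $[-\delta,\delta]^n$. It has $\mathcal I(q)=(20\pi)^2I_n$, so by \eqref{eq:fisher} a shift by $sm_t$ changes it by at most $|s|/16$ in $L_1$. Thus Lemma~\ref{lem:steer} applies to the density $\rho\otimes q$, the set $RQ\times[-\delta,\delta]^n$ and the vectors $(V(e_t+m_t),m_t)$ for $t\in G$. We obtain a strategy with biases $|c'_t|\le\frac54$ such that the numbers $g_t:=c'_t+\varepsilon_t$ always satisfy
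\[
 \sum_{t\in G}g_tV(e_t+m_t)\in RQ\quad\text{and}\quad\mu:=\sum_{t\in G}g_tm_t\in[-\delta,\delta]^n.
\]
The coordinate $\mu_s$ depends only on the $g_t$ with $t<s$, so it is known before step $s$. Put $c'_s:=0$ for $s\notin G$, and announce the bias $c_s:=c'_s+\mu_s$ at step $s$. Then $|c_s|\le\frac{13}{10}$ and $c+\varepsilon=\sum_{t\in G}g_t(e_t+m_t)$. This proves the claim.

\medskip\noindent{\bf Claim II.} \emph{The vectors $v_1,\ldots,v_n$ are $([n],\frac32)$-steerable into $\frac{10}9RQ$.}

\smallskip\noindent Consider all sets $G$ for which the vectors are $(G,\frac{13}{10})$-steerable into $RQ$. By Claim I and the minimax theorem, there is a probability distribution $(\lambda_G)$ on these sets with $\pi_t:=\sum_{G\ni t}\lambda_G\ge\frac9{10}$ for every $t$. Run all the strategies in parallel. If their biases at step $t$ are $c_t^G$, announce $c_t:=\frac{10}9\sum_G\lambda_Gc^G_t$, so that $|c_t|\le\frac{13}9$. On receiving $\varepsilon_t$, give the noise $\varepsilon_t^G:=\frac9{10\pi_t}\varepsilon_t\in[-1,1]$ to each strategy with $t\in G$, and $\varepsilon^G_t:=0$ to the others. Then $c+\varepsilon=\frac{10}9\sum_G\lambda_G(c^G+\varepsilon^G)$, and the claim follows from convexity of $Q$.

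\medskip Finally we play the online game. Given $f_t$, compute the bias $c_t$ of Claim II. As $|c_t+f_t|\le2$, there is a sign $x_t$ for which $\varepsilon_t:=x_t-f_t-c_t$ lies in $[-1,1]$. Choose this sign and pass $\varepsilon_t$ to the strategy as its noise. At the end $V(x-f)=V(c+\varepsilon)\in\frac{10}9RQ$.
\end{proof}

\section{Online discrepancy in an arbitrary norm}

To apply Theorem~\ref{thm:det} we turn entropies into determinants. The point is that the optimal random vector for any weighted sum of the $D_k$ is log-concave.

\begin{lemma}\label{lem:entdet}
Let $r>\ent(V,Q)$ and $P:=\{x\in\R^n:Vx\in rQ\}$. For every $w\in\R^n_{>0}$ there is a matrix $A$, admissible for $(I_n,P)$, with $\Lambda_w(A)\lesssim\|w\|_1$.
\end{lemma}

\begin{proof}
Number the columns so that $w_1\ge\cdots\ge w_n$. For a random vector $X$, let $\delta_k(X)$ be the expected relative entropy of the law of $X_k$ given $X_{>k}$ with respect to $\gamma_1$. The chain rule says $D_k=\delta_1+\cdots+\delta_k$, so
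\[
 F(X):=\sum_kw_k\delta_k(X)=\sum_k(w_k-w_{k+1})D_k(X).
\]
By assumption some $X\in P$ has $F(X)\le3\|w\|_1$. Define $Z_0:=\one_P$ and
\[
 Z_k(x_{k+1},\ldots,x_n):=\Big(\int Z_{k-1}(x_k,\ldots,x_n)^{1/w_k}\,d\gamma_1(x_k)\Big)^{w_k}.
\]
These functions are even, log-concave and at most $1$. The constant $Z_n$ is positive because $P$ has nonempty interior. The Gibbs variational inequality, applied conditionally on $X_{>k}$, gives
\[
 w_k\delta_k(X)\ge\E[\ln Z_{k-1}(X_{\ge k})]-\E[\ln Z_k(X_{>k})].
\]
Inductively all these expectations are finite, and summing gives $F(X)\ge-\ln Z_n$. Equality holds for the random vector $Y$ in which $Y_k$ given $Y_{>k}$ has density $(Z_{k-1}/Z_k)^{1/w_k}$ with respect to $\gamma_1$. So $F(Y)\le3\|w\|_1$. The density of $Y$ with respect to $\gamma_n$ is proportional to
\[
 \one_P\cdot\prod_{k=1}^{n-1}Z_k^{\,1/w_{k+1}-1/w_k}.
\]
All exponents are nonnegative, so this function is even and log-concave. Hence the covariance matrix $\Sigma$ of $Y$ satisfies $0\prec\Sigma\preceq I_n$.

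The error of the best linear prediction of $Y_{\le k}$ from $Y_{>k}$ has covariance $((\Sigma^{-1})_{[k]})^{-1}$. Gaussians maximize differential entropy $h$ for a given covariance, and therefore
\[
 D_k(Y)\ge\tfrac k2\ln(2\pi)-h(Y_{\le k}\mid Y_{>k})\ge\tfrac12\ln\det(\Sigma^{-1})_{[k]}-\tfrac k2.
\]
With \eqref{eq:abel} we get $\Lambda_w(\Sigma^{-1})\le2F(Y)+\|w\|_1\le7\|w\|_1$.

The body $P':=P\cap\sqrt nB_2^n$ satisfies $\E\|Y\|_{P'}\le2$. Apply Theorem~\ref{thm:harge} to $\Sigma^{-1/2}Y$ and $\Sigma^{-1/2}P'$, and map back. This gives a density supported in $P$ whose Fisher information is at most $A:=C'\Sigma^{-1}$, for a universal $C'\ge1$. Averaging it with its reflection preserves the bound on shifts from \eqref{eq:fisher}. So $A$ is admissible, and $\Lambda_w(A)\le(7+\ln C')\|w\|_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ent}]
The upper bound follows from Lemma~\ref{lem:entdet} and Theorem~\ref{thm:det} applied to $(I_n,P)$.

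For the lower bound let $r>\odisc(V,Q)$, fix a numbering of the columns, and present them in the order $n,n-1,\ldots,1$. By backward induction, the partial sums from which the player can still reach $rQ$ form a closed set at each step. So the strategy that chooses $+1$ whenever this is a winning move is measurable. Play it against independent shifts $f_t$ that are uniform on $[-\frac12,\frac12]$, and let $X:=x-f$. Then $VX\in rQ$ and $|X_k|\le\frac32$.

The value $X_k$ determines $x_k$, which is its sign, and hence also $f_k$. Given $X_{>k}$, the map $f_k\mapsto X_k$ is thus injective and piecewise a translation, so $X_k$ has conditional density at most $1$. It follows that $\delta_k(X)\le\frac12\ln(2\pi)+\frac98\le3$, and $D_k(X)\le3k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
Let $r>\max_i\odisc(V,Q_i)$ and $P_i:=\{x:Vx\in rQ_i\}$. Given $w$, Theorem~\ref{thm:ent} and Lemma~\ref{lem:entdet} provide matrices $A,B$ that are admissible for $(I_n,P_1)$ and $(I_n,P_2)$ and have $\Lambda_w(A),\Lambda_w(B)\lesssim\|w\|_1$. The product of the two densities shows that $2(A+B)$ is admissible for the map $x\mapsto(x,x)$ and the set $P_1\times P_2$. Since $A_S,B_S\succeq I$,
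\[
 \det(A_S+B_S)\le\det A_S\cdot\det(I+B_S)\le2^{|S|}\det A_S\cdot\det B_S.
\]
Hence $\Lambda_w(2(A+B))\lesssim\|w\|_1$. By Theorem~\ref{thm:det} the player can force $x-f\in C(P_1\cap P_2)$ for a universal $C$.
\end{proof}

\section{The vector balancing constant $\vb(K,Q)$}

From now on $K$ and $Q$ are unconditional. For $w\in\R^d$ and $0\le j\le\log_2d$ we abbreviate
\[
 \theta_j(w):=\max_{s\in\rms(K)}(w\odot s)^*_{2^j},\qquad\beta:=\max_{w\in Q^\circ}\sum_j2^{3j/2}\theta_j(w).
\]
For each numbering of the vectors we will find one box inside $O(\beta)Q$ that serves all initial segments at once.

\subsection{Admissible matrices for boxes}

Let $g(\lambda):=-\ln(1-e^{-\lambda})$ for $\lambda>0$, and $g(\infty):=0$. This function is convex and decreasing, and $g(\lambda)\ge\max\{e^{-\lambda},\ln\frac1\lambda\}$. For $V\in\R^{d\times n}$ write
\[
 \sigma_i(k):=\Big(\sum_{t\le k}V_{it}^2\Big)^{1/2}.
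\]
The hypothesis of the next lemma is a version of the classical condition for a partial coloring~\cite{Spe85,LM12}, imposed along a chain.

\begin{lemma}\label{lem:box}
Let $\Delta\in\R^d_{>0}$ and $\alpha\ge1$ satisfy
\begin{equation}\label{eq:chain}
 \sum_{i=1}^dg\Big(\frac{\Delta_i}{\sigma_i(k)}\Big)\le\alpha k\qquad\text{for all }k\in[n],
\end{equation}
and let $P:=\{x\in\R^n:|(Vx)_i|\le64\Delta_i\ \forall i\}$. Then some $A$ that is admissible for $(I_n,P)$ has $\ln\det A_{[k]}\lesssim\alpha k$ for all $k\in[n]$.
\end{lemma}

\begin{proof}
After scaling the rows we may assume $\Delta_i=1$. We cut row $i$ into pieces. Let $a_{i,0}$ be its restriction to $\{t:\sigma_i(t)>1\}$, and for $m\ge1$ let $a_{i,m}$ be its restriction to $\{t:2^{-m}<\sigma_i(t)\le2^{1-m}\}$. The pieces sum to the row and only finitely many are nonzero. Put $b_m:=16\cdot2^{-m/2}$ and $y_{i,m}:=a_{i,m}/b_m$. Then $\sum_mb_m\le64$, and
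\begin{equation}\label{eq:piece}
 \|y_{i,m}\|_2\le2^{1-m}/b_m=\tfrac18\,2^{-m/2}\qquad\text{for }m\ge1.
\end{equation}

Let $\psi(s):=\big(1-(2|s|-1)_+^3\big)_+^3$ and $\varphi:=-\ln\psi$. The function $\psi$ is even, log-concave and $C^2$. It equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $(-1,1)$. On $(-1,1)$, the function $\varphi''$ is nondecreasing in $|s|$ and $\varphi''\psi$ is bounded. Consider the even density
\[
 \rho(x)\ \propto\ e^{-\|x\|_2^2/2}\prod_{i,m}\psi(\langle y_{i,m},x\rangle).
\]
It is supported in $P$. It is $C^2$, and its Hessian integrates to zero and vanishes wherever $\rho$ does. Hence
\[
 A:=\mathcal I(\rho)=\int\rho\,\nabla^2(-\ln\rho)=I_n+\sum_{i,m}\kappa_{i,m}\,y_{i,m}y_{i,m}^\top,
\]
where $\kappa_{i,m}:=\E_{x\sim\rho}[\varphi''(\langle y_{i,m},x\rangle)]$. This matrix is admissible by \eqref{eq:fisher}.

To bound $\kappa_{i,m}$, suppose $\tau:=\|y_{i,m}\|_2>0$. The variable $\langle y_{i,m},x\rangle$ has density proportional to $\psi(s)e^{-s^2/(2\tau^2)}H(s)$, where $H$ is even and log-concave by Pr\'ekopa's theorem. As $H$ is nonincreasing and $\varphi''$ is nondecreasing in $|s|$, removing $H$ can only increase the mean of $\varphi''$. Therefore
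\[
 \kappa_{i,m}\le\frac{\int\varphi''(s)\psi(s)e^{-s^2/(2\tau^2)}\,ds}{\int\psi(s)e^{-s^2/(2\tau^2)}\,ds}\lesssim\frac{e^{-1/(8\tau^2)}}{\min\{1,\tau\}}.
\]
In particular $\kappa_{i,0}\lesssim1$. For $m\ge1$, \eqref{eq:piece} gives $\kappa_{i,m}\|y_{i,m}\|_2^2\lesssim e^{-2^m}$.

Fix $k$, let $y'_{i,m}$ be the restriction of $y_{i,m}$ to $[k]$, and let $\lambda_i:=1/\sigma_i(k)$. By Hadamard's inequality,
\[
 \ln\det A_{[k]}\le\sum_{i,m}\ln\big(1+\kappa_{i,m}\|y'_{i,m}\|_2^2\big).
\]
Note that $y'_{i,m}=0$ unless $2^m>\lambda_i$. So the terms of row $i$ with $m\ge1$ add up to $O(e^{-\lambda_i})$. The term with $m=0$ appears only if $\lambda_i<1$, and then it is $O(1+\ln\frac1{\lambda_i})$. Both bounds are $O(g(\lambda_i))$, and \eqref{eq:chain} finishes the proof.
\end{proof}

\subsection{Choosing the box}

\begin{lemma}\label{lem:choose}
There is a universal constant $\alpha$ such that for all $v_1,\ldots,v_n\in K$ some $\Delta\in\R^d_{>0}$ with $\|\Delta\|_Q\lesssim\beta$ satisfies \eqref{eq:chain}.
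\end{lemma}

\begin{proof}
For a fixed $\alpha$, the set $\mathcal D$ of all $\Delta$ satisfying \eqref{eq:chain} is nonempty, convex and closed under increasing coordinates. Let $r:=\inf_{\Delta\in\mathcal D}\|\Delta\|_Q$. We may assume $r>0$. Separating $\mathcal D$ from the interior of $rQ$ gives a $w\in Q^\circ$ with $\langle w,\Delta\rangle\ge r$ on $\mathcal D$, and necessarily $w\ge0$. So it suffices to find one $\Delta\in\mathcal D$ with $\langle w,\Delta\rangle\lesssim\beta$.

Write $\theta_j:=\theta_j(w)$ and set $v_t:=0$ for $t>n$. For $0\le\ell\le\lceil\log_2n\rceil$, the vector $2^{-\ell/2}\sigma(2^\ell)$ lies in $\rms(K)$. Rank the rows in decreasing order of $w_i\sigma_i(2^\ell)$, and let $B_{\ell,j}$ be the set of rows with rank in $[2^j,2^{j+1})$. Then $|B_{\ell,j}|\le2^j$ and
\[
 w_i\sigma_i(2^\ell)\le2^{\ell/2}\theta_j\qquad\text{for }i\in B_{\ell,j}.
\]
For rows with $w_i>0$, define $\Delta_i$ by
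\[
 w_i\Delta_i:=\frac\beta d+\sum_{(\ell,j)\,:\,i\in B_{\ell,j}}2^{-|j-\ell|/4}\,2^{j/2}\theta_j.
\]
For rows with $w_i=0$, take $\Delta_i$ so large that together they contribute at most $1$ to each sum in \eqref{eq:chain}. Then
\[
 \langle w,\Delta\rangle\le\beta+\sum_j2^{3j/2}\theta_j\sum_\ell2^{-|j-\ell|/4}\lesssim\beta.
\]
A row $i\in B_{\ell,j}$ with $w_i>0$ has $\Delta_i/\sigma_i(2^\ell)\ge2^{(j-\ell)/2-|j-\ell|/4}$. Hence
\[
 \sum_{i=1}^dg\Big(\frac{\Delta_i}{\sigma_i(2^\ell)}\Big)\le1+2^\ell\Big(\sum_{u\ge0}2^ug(2^{u/4})+\sum_{u\ge1}2^{-u}g(2^{-3u/4})\Big)\lesssim2^\ell.
\]
The left side of \eqref{eq:chain} is nondecreasing in $k$. Rounding $k$ up to a power of two therefore proves \eqref{eq:chain} with a universal $\alpha$.
\end{proof}

\subsection{The lower bound}

Unconditionality lets us place independent hard instances on disjoint sets of coordinates, and their discrepancies add up against a functional $w$.

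\begin{lemma}\label{lem:lower}
Let $w\in Q^\circ$ be nonnegative and let $B_0,\ldots,B_J\subseteq[d]$ be disjoint and nonempty. Let $s^{(j)}\in\rms(K)$ and $\tau_j\ge0$ satisfy $w_is^{(j)}_i\ge\tau_j$ for all $i\in B_j$. Then $\vb(K,Q)\gtrsim\sum_j|B_j|^{3/2}\tau_j$.
\end{lemma}

\begin{proof}
Fix $j$ and put $m:=|B_j|$. Take a random vector in $K$ that realizes $s^{(j)}$, multiply its coordinates by independent random signs, and set those outside $B_j$ to zero. The result $v$ still lies in $K$. The second moment matrix of $w\odot v\in\R^{B_j}$ is diagonal with entries at least $\tau_j^2$. So the $m\times m$ matrix $W$ whose columns are independent copies of $w\odot v$ has $\E[(\det W)^2]\ge m!\,\tau_j^{2m}$. Fix an outcome with $|\det W|\ge\sqrt{m!}\,\tau_j^m$.

Let $r_j:=\max_{f\in[-1,1]^m}\min_{x\in\{-1,1\}^m}\|W(x-f)\|_1$. The parallelepiped $W[-1,1]^m$ is covered by $2^m$ translates of $r_jB_1^m$. Comparing volumes gives $|\det W|\le(2r_j)^m/m!$, and so $r_j\ge\frac12(m/e)^{3/2}\tau_j$.

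Collect the chosen vectors of all blocks in one matrix $V$, and the maximizing points in one vector $f$. Since $Q^\circ$ is unconditional, every choice of signs $x$ has
\[
 \|V(x-f)\|_Q\ge\sum_iw_i\,|(V(x-f))_i|\ge\sum_jr_j.
\]
The claim follows from Theorem~\ref{thm:lsv}.
\end{proof}

\subsection{Proof of the main theorem}

We will use the following observation twice. If $S_0,S_1,\ldots$ are sets with $|S_j|=2^j$, then one can greedily choose disjoint subsets $B_j\subseteq S_j$ with $|B_j|=\lceil2^{j-1}\rceil$. Indeed, for $j\ge1$ the earlier subsets use only $2^{j-1}$ elements in total.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the lower bound, let $w\ge0$ attain $\beta$ and let $s^{(j)}$ attain $\theta_j(w)$. Let $S_j$ index the $2^j$ largest coordinates of $w\odot s^{(j)}$, and choose the $B_j$ as above. Lemma~\ref{lem:lower} with $\tau_j=\theta_j(w)$ gives $\vb(K,Q)\gtrsim\beta$.

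For the upper bound, let the columns of $V\in\R^{d\times n}$ lie in $K$. Let $P:=\{x:Vx\in C\beta Q\}$ for a large universal $C$. Given weights $\omega\in\R^n_{>0}$, number the columns by decreasing weight, and take $\Delta$ from Lemma~\ref{lem:choose} for this numbering. As $Q$ is unconditional, the box $\prod_i[-64\Delta_i,64\Delta_i]$ lies in $C\beta Q$. So the matrix $A$ from Lemma~\ref{lem:box} is admissible for $(I_n,P)$, and \eqref{eq:abel} gives $\Lambda_\omega(A)\lesssim\|\omega\|_1$. The set $P$ does not depend on $\omega$. Theorem~\ref{thm:det} now yields $\odisc(V,Q)\lesssim\beta$, and in particular $\vb(K,Q)\lesssim\beta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sym}]
Let $y:=(\sqrt m\,t_m)_{m=1}^d$. For $w\in Q^\circ$ and $s\in\rms(K)$ we have $(w\odot s)^*_1\le w_1^*t_1$ and $(w\odot s)^*_{2m}\le w^*_mt_m$. Both $w^*_m$ and $t_m$ are nonincreasing in $m$, and $w^*\in Q^\circ$. Hence
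\[
 \sum_j2^{3j/2}\theta_j(w)\lesssim\sum_j2^{3j/2}w^*_{2^j}t_{2^j}\lesssim\langle w^*,y\rangle\le\|y\|_Q.
\]
Conversely, take a nonnegative $z\in Q^\circ$ with $\langle z,y\rangle=\|y\|_Q$, and let $Z_j$ be the sum of the $z_i$ with $2^j\le i<2^{j+1}$. Let $s^{(j)}$ attain $t_{2^j}$, let $S_j$ index its $2^j$ largest coordinates, and choose the $B_j$ as above. Let $w$ equal $2^{-j-1}Z_j$ on $B_j$ and $0$ elsewhere.

The body $Q^\circ$ is closed under averaging, permuting and deleting coordinates. So the part of $2w$ with the last index $j$ lies in $Q^\circ$, and so does the rest of $2w$. Thus $w\in Q^\circ$, and Lemma~\ref{lem:lower} gives $\vb(K,Q)\gtrsim\sum_jZ_j2^{j/2}t_{2^j}\gtrsim\langle z,y\rangle$.
\end{proof}

\section{Open problems}

Our strategies come from a minimax argument and from an induction that adds one dimension per vector. Neither step is efficient. For the Koml\'os problem a polynomial time algorithm is known~\cite{GFL26b}.

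\begin{question}
Given a membership oracle for $Q$, can signs that attain the bound of Theorem~\ref{thm:main} be found in polynomial time?
\end{question}

Theorem~\ref{thm:main} allows any number of vectors. With only $n<d$ vectors, factors such as the $\sqrt{\log(2d/n)}$ in Spencer's Theorem appear, and the formula does not account for them.

\begin{question}
Is there a similar formula for unconditional bodies when the number of vectors is prescribed?
\end{question}

Finally, our results control the full sum only. We were not able to settle the version of Schechtman's question for partial sums, which holds for the Euclidean ball by~\cite{OAI26}.

\begin{question}
Can every sequence of vectors in a zonotope $K\subseteq\R^d$ be signed so that all partial sums lie in $O(\sqrt d)K$?
\end{question}

\appendix

\section{Steering with a shift-stable density}\label{app}

The lifting and rearrangement below are those of~\cite{GFL26}. Keeping the added coordinate and following its mean through the induction is the device of~\cite{KL26}.

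\begin{proof}[Proof of Lemma~\ref{lem:steer}]
We drop the assumption that $\rho$ is even and let $y_0$ be its barycenter. We show by induction on $n$, in all dimensions $N$ at once, that the player can force $y_0+\sum_t(c_t+\varepsilon_t)u_t\in Q$. For $n=0$ this holds because $Q$ is closed and convex.

Let $n\ge1$, $u:=u_n$ and $\ell:=\frac94$. We may assume that $\rho$ vanishes outside $Q$. For $y\in\R^N$ let
\[
 I_y:=\{s\in[-\ell,\ell]:y+su\in Q\},\qquad h_y(s):=\tfrac1{2\ell}\,\rho(y+su)\quad(|s|\le\ell).
\]
Let $h_y^*$ be the decreasing rearrangement of $h_y$ on $[0,2\ell]$. Then $\rho'(y,\sigma):=h^*_y(\sigma)$ is a probability density on $\R^{N+1}$. It is supported in
\[
 Q':=\{(y,\sigma):I_y\ne\emptyset,\ 0\le\sigma\le|I_y|\},
\]
which is closed and convex because $Q$ is. Rearrangement is a contraction in $L_1$, so $\rho'$ satisfies the hypothesis for the vectors $(u_t,0)$.

The barycenter of $\rho'$ is $(y_0,\bar\sigma)$ for some $\bar\sigma$. By the layer-cake formula,
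\[
 \int\sigma h^*_y(\sigma)\,d\sigma=\frac12\iint\min\{h_y(s),h_y(s')\}\,ds\,ds'.
\]
The hypothesis gives $\int\min\{\rho(y+su),\rho(y+s'u)\}\,dy\ge1-|s-s'|/16$. The mean of $|s-s'|$ over $[-\ell,\ell]^2$ is $\frac{2\ell}3=\frac32$. Therefore
\[
 \bar\sigma\ge\ell\Big(1-\frac3{32}\Big)>2.
\]
By induction the player can play the first $n-1$ steps so that $y:=y_0+\sum_{t<n}(c_t+\varepsilon_t)u_t$ satisfies $(y,\bar\sigma)\in Q'$. Then $I_y$ contains an interval $[c_n-1,c_n+1]$, and $|c_n|\le\ell-1=\frac54$. With this bias, $y+(c_n+\varepsilon_n)u\in Q$ for every $\varepsilon_n\in[-1,1]$.
\end{proof}

\end{document}
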